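# The distortion of graph edit distance, and optimal embeddings of quotients by finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the edit distance on all unlabelled $n$-vertex graphs has $L_p$ distortion $n^{1+o(1)}$ for every fixed $1\le p<\infty$. For graphs of bounded degree the distortion is $\Theta(n)$. We also determine the worst-case cost of taking a quotient by a finite group $\Gamma$. Euclidean distortion grows by a factor $O(\sqrt{\log|\Gamma|})$, $L_1$ distortion grows by a factor $O(\log|\Gamma|)$, and both orders are optimal. The best previous Euclidean bound was $O(|\Gamma|^{5/2}\sqrt{\log|\Gamma|})$.

## 1. Introduction

Let $\mathcal G_n$ be the set of isomorphism classes of $n$-vertex graphs, with the edit distance
$$\operatorname{ed}(G,H)=\min_{\sigma\in S_n}|E(G)\,\triangle\,\sigma E(H)|.$$
More generally, if a finite group $\Gamma$ acts isometrically on a metric space $X$, the orbit space $X/\Gamma$ has the metric $\min_g d(x,gy)$. Let $c_p(X)$ be the least bi-Lipschitz distortion of an embedding of $X$ into an $L_p$ space. The symbols $\lesssim$ and $\gtrsim$ hide absolute constants, and logarithms are natural.

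Liu, Wang, Tian and Wang [1] observe that few exact distortion orders are known for graph edit distance, even on restricted classes. They prove $c_2=\Theta(n^{1/4})$ and $c_1\le2$ for disjoint unions of cliques. We treat all graphs, and all quotients by finite groups.

**Theorem 1 (graphs).** For all large $n$,
$$n\lesssim c_1(\mathcal G_n)\lesssim n\log n,\qquad n\sqrt{\frac{\log n}{\log\log n}}\lesssim c_2(\mathcal G_n)\lesssim n\log^{3/2}n .$$
There is an absolute constant $D_0$ such that the $n$-vertex graphs of maximum degree at most $D_0$ satisfy $n/p\lesssim c_p\lesssim n$ for all $1\le p<\infty$. Since $c_p\le c_2$, it follows that $c_p(\mathcal G_n)=n^{1+o(1)}$ for every fixed $p$.

Thus, on bounded-degree graphs, no embedding improves by more than a constant factor on giving each isomorphism class its own basis vector.

**Theorem 2 (quotients).** If a finite group $\Gamma$ acts isometrically on a metric space $X$, then
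$$c_2(X/\Gamma)\lesssim\sqrt{\log(2|\Gamma|)}\;c_2(X),\qquad c_1(X/\Gamma)\lesssim\log(2|\Gamma|)\;c_1(X).$$
In particular, $c_2(\mathbb R^d/\Gamma)\lesssim\sqrt{\log(2|\Gamma|)}$ for every finite $\Gamma\le O(d)$. Neither order of growth can be improved.

For multisets $X,Y$ of $N$ points of $\{0,1\}^d$, let $\operatorname{EMD}(X,Y)$ be the least average Hamming length of a perfect matching between them.

**Theorem 3 (earth mover distance).** The $N$-point multisets in $\{0,1\}^d$, with the metric $\operatorname{EMD}$, embed into $L_1$ with distortion $O(\log 2N)$, independently of $d$. This order is optimal.

**Corollary 4.** The space of weighted graphs, meaning real symmetric $n\times n$ matrices modulo relabelling with the Frobenius distance, satisfies $\sqrt n\lesssim c_2\lesssim\sqrt{n\log n}$. The space of $n$-point clouds in $\mathbb R^d$ with the 2-Wasserstein distance satisfies $c_2\lesssim\sqrt{n\log n}$ for every $d$.

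### Previous results

| Quantity | Previously | Here |
|---|---|---|
| $c_1(\mathcal G_n)$, lower bound | $(\log n)^{2-o(1)}$ | $\Omega(n)$ |
| $c_1(\mathcal G_n)$, upper bound | $O(n\log^2n)$ | $O(n\log n)$ |
| $c_2(\mathcal G_n)$, lower bound | $\Omega(n)$ | $\Omega(n\sqrt{\log n/\log\log n})$ |
| $c_2(\mathcal G_n)$, upper bound | $O(n^{3/2}\log n)$ | $O(n\log^{3/2}n)$ |
| $c_2(\mathbb R^d/\Gamma)$, $\Gamma$ of order $N$ | $O(N^{5/2}\sqrt{\log N})$ | $O(\sqrt{\log N})$ |
| $c_1$ of $N$-point EMD | $O(\log N\log d)$ | $O(\log N)$ |

The first four earlier bounds are what known general results give when applied to graphs. The lower bounds come from Khot and Naor's work on quotients of the cube [2], combined in the first row with Bourgain–Kalai [3]. The $L_1$ upper bound follows by regarding orbits as multisets and using the EMD embedding of Andoni, Indyk and Krauthgamer [4], which is the last row. Taking the square root of that $L_1$ metric gives the fourth row. For EMD, a factor $\widetilde O(\log N)$ was known for data-dependent trees and hashing [5, 6].

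Estimating $c_2(\mathbb R^d/\Gamma)$ is the basic problem of bilipschitz invariant theory [7, 8]. The earlier bound is due to Mixon and Qaddura [9]. It is described as the best known in [8], and it is still the bound quoted in December 2026 [10]. For weighted graphs, [8] proves that the distortion is unbounded. For point clouds, [11] gives $O(n^2)$.

The lower bounds showing that Theorems 2 and 3 are optimal are essentially in [2]. The matching upper bounds are new.

Theorem 1 leaves gaps of roughly $\log n$ for unrestricted graphs. Our embeddings are given by formulas evaluated on a single input, but we do not claim that they are efficiently computable.

### Two standard inequalities

For probability densities $P,Q$ and numbers $a,b\ge0$,
$$\|\sqrt P-\sqrt Q\|_2^2\le2\operatorname{TV}(P,Q),\qquad \|a\sqrt P-b\sqrt Q\|_2\ge a\operatorname{TV}(P,Q).\tag{1}$$
For the second inequality, put $A=\langle\sqrt P,\sqrt Q\rangle$. The left side is at least $a\sqrt{1-A^2}$, and $2\operatorname{TV}(P,Q)\le\|\sqrt P-\sqrt Q\|_2\|\sqrt P+\sqrt Q\|_2=2\sqrt{1-A^2}$.

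We also use the standard fact that $c_p(X)$ is the supremum of $c_p$ over the finite subsets of $X$.

## 2. Euclidean quotients

We blur an orbit with Gaussian noise at every scale and record the square root of the resulting density. Related maps were used for flat tori [12, 13]. We weight each scale by the information it reveals about a random point of the orbit, and the total information is at most $\log|\Gamma|$. This accounting is in the spirit of measured descent [14].

### 2.1 Gaussian observations

Let $X$ be a finitely supported random vector in $\mathbb R^d$, and let $Z$ be an independent standard Gaussian. For $t>0$ put
$$Y=X+t^{-1/2}Z,\qquad I(t)=I(X;Y),\qquad M(t)=\mathbb E\,|X-\mathbb E[X\mid Y]|^2 ,$$
where $I(X;Y)$ is mutual information. The function $M$ is continuous and nonincreasing. The identity of Guo, Shamai and Verdú [15] states that
$$I(t)=\tfrac12\int_0^tM(s)\,ds.\tag{2}$$

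Suppose that $X$ is an equal mixture of two laws whose supports are at distance at least $r$. Let $P,Q$ be the two corresponding densities of $Y$. The squared distances from any point to the two supports sum to at least $r^2/2$. Hence
$$M(t)\ge\frac{r^2}4\int\min(P,Q)=\frac{r^2}4\bigl(1-\operatorname{TV}(P,Q)\bigr).\tag{3}$$

Now fix a finite $\Gamma\le O(d)$, and let $\gamma$ be uniform in $\Gamma$. For $X=\gamma x$, write $I_x,M_x$ for the functions above, $P_{x,t}$ for the density of $Y$, and $m_{x,t}(z)=\mathbb E[\gamma x\mid Y=z]$. Put $\bar x=\mathbb E\gamma x$. All of these depend only on the orbit of $x$. Since $I_x\le\log|\Gamma|$, (2) shows that $M_x(t)\to0$ as $t\to\infty$.

**Lemma 5.**

(a) The map $x\mapsto\sqrt{P_{x,t}}\in L_2(\mathbb R^d)$ is $\frac12\sqrt t$-Lipschitz.

(b) $|\nabla_xI_x(t)|^2\le t^2M_x(t)$.

(c) If $g\in\Gamma$, $r=|gx-x|$ and $tr^2\le9$, then $M_x(t)\ge r^2/100$.

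*Proof.* (a) By joint convexity of the squared Hellinger distance,
$$\|\sqrt{P_{x,t}}-\sqrt{P_{y,t}}\|_2^2\le2\bigl(1-e^{-t|x-y|^2/8}\bigr)\le t|x-y|^2/4 .$$

(b) Up to a term independent of $x$, we have $I_x(t)=-\mathbb E\log P_{x,t}(\gamma x+t^{-1/2}Z)$. Differentiate in a direction $v$. The derivative through the subscript of $P_{x,t}$ has mean zero, because $\int P_{x,t}=1$. Direct differentiation gives $\nabla_z\log P_{x,t}(z)=t(m_{x,t}(z)-z)$. Since $Z$ is independent of $\gamma$,
$$\partial_vI_x(t)=t\,\mathbb E\langle Y-m_{x,t}(Y),\gamma v\rangle=t\,\mathbb E\langle\gamma x-m_{x,t}(Y),\gamma v\rangle .$$
Apply Cauchy–Schwarz.

(c) For an independent fair bit $\beta$, the vector $\gamma g^\beta x$ has the law of $\gamma x$. Revealing $\gamma$ can only decrease the estimation error, and it leaves two equally likely points at distance $r$. By (3),
$$M_x(t)\ge\frac{r^2}4\Pr\bigl(|Z_1|\ge r\sqrt t/2\bigr)\ge\frac{r^2}4\Pr(|Z_1|\ge3/2)\ge\frac{r^2}{100}.\qquad\square$$

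### 2.2 Finding a scale that separates two orbits

Put $\varepsilon=10^{-4}$. Let $x,y$ be closest representatives of two distinct orbits, and put $\delta=|x-y|$ and $T(t)=\operatorname{TV}(P_{x,t},P_{y,t})$. Adding noise cannot increase total variation, so $T$ is nondecreasing.

**Lemma 6.** Either $|\bar x-\bar y|\ge4\delta/5$, or, after possibly exchanging $x$ and $y$, there are $\rho\ge\delta$ and $t\ge\rho^{-2}$ with
$$M_x(t)=\varepsilon\rho^2,\qquad T(2t)\ge\frac{\delta}{20\rho}.$$

*Proof.* **Case 1: $\max(M_x,M_y)>\varepsilon\delta^2$ at $\delta^{-2}$.** Take $\rho=\delta$. Choose $t>\delta^{-2}$ at which the maximum equals $\varepsilon\delta^2$, and assume that $M_x$ attains it.

Let $X$ equal $\gamma x$ or $\gamma y$ according to a fair bit $\beta$, and let $I,M$ refer to this $X$. Put $J(s)=I(\beta;X+s^{-1/2}Z)$. By the chain rule, $J=I-\frac12(I_x+I_y)$. Also $0\le J\le T$, because a bit with success probability $p$ has entropy at least $\log2-|2p-1|$.

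If $T(2t)\ge1/2$, we are done. Otherwise (3) gives $M(s)\ge\delta^2/8$ on $[t,2t]$. Then (2) yields
$$T(2t)\ge J(2t)-J(t)\ge\frac{t\delta^2}2\Bigl(\frac18-\varepsilon\Bigr)>\frac1{20}.$$

**Case 2: $M_x(\delta^{-2}),M_y(\delta^{-2})\le\varepsilon\delta^2$.** By Lemma 5(c), no displacement $|gx-x|$ or $|gy-y|$ lies in $(\delta/10,3\delta]$. Therefore
$$\Lambda=\{g\in\Gamma:|gx-x|\le\delta/10\}$$
is closed under products, and so is a subgroup. For $g\in\Lambda$ we have $|gy-y|\le2.1\delta$, and hence $|gy-y|\le\delta/10$.

Let $u=|\Lambda|^{-1}\sum_{g\in\Lambda}g(y-x)$. This is the orthogonal projection of $y-x$ onto the $\Lambda$-fixed subspace. It lies within $\delta/5$ of $y-x$, so $4\delta/5\le|u|\le\delta$. If $\Lambda=\Gamma$, then $u=\bar y-\bar x$ and we are done.

Otherwise put $\rho=\min_{g\notin\Lambda}|gx-x|>3\delta$. Lemma 5(c) and the case hypothesis give
$$M_x(\rho^{-2})>\varepsilon\rho^2>M_x(\delta^{-2}).$$
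Choose $t\in(\rho^{-2},\delta^{-2})$ with $M_x(t)=\varepsilon\rho^2$, and put $\theta=\delta\sqrt t\in(\delta/\rho,1)$. Define
$$f(z)=\operatorname{sign}\langle z-gx,gu\rangle\quad\text{if }|m_{x,t}(z)-gx|<\rho/2\text{ for some }g\in\Gamma,$$
and $f(z)=0$ if there is no such $g$. Two admissible elements $g$ lie in the same left coset of $\Lambda$. Since $\Lambda$ fixes $u$, the function $f$ is well defined. It is $\Gamma$-invariant because $m_{x,t}$ is equivariant. Writing $Y_x=x+t^{-1/2}Z$ and $Y_y=y+t^{-1/2}Z$, we therefore have
$$2T(t)\ge\mathbb Ef(Y_y)-\mathbb Ef(Y_x).$$

Compare $f$ with $f_0(z)=\operatorname{sign}\langle z-x,u\rangle$. We have
$$\mathbb Ef_0(Y_y)-\mathbb Ef_0(Y_x)=\Pr\bigl(|Z_1|\le|u|\sqrt t\bigr)\ge0.38\,\theta .$$
By equivariance, $M_x(t)=\mathbb E|m_{x,t}(Y_x)-x|^2$. Markov's inequality then gives $\Pr[f(Y_x)\ne f_0(Y_x)]\le4\varepsilon$. The likelihood ratio of $Y_y$ with respect to $Y_x$ has variance $e^{\theta^2}-1\le2\theta^2$. By Cauchy–Schwarz,
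$$|\mathbb E(f-f_0)(Y_y)-\mathbb E(f-f_0)(Y_x)|\le2\sqrt{4\varepsilon}\cdot\sqrt2\,\theta\le0.06\,\theta .$$
Thus $T(2t)\ge T(t)\ge0.16\,\theta\ge\delta/(20\rho)$. $\square$

### 2.3 Proof of the Euclidean bound in Theorem 2

For $j\in\mathbb Z$ put $t_j=2^j$ and $a_j(x)=I_x(t_{j+1})-I_x(t_j)$. By (2),
$$\sum_ja_j(x)\le\log|\Gamma|,\qquad\tfrac12t_jM_x(t_{j+1})\le a_j(x)\le\tfrac12t_j|x|^2.\tag{4}$$
Let $\chi(a)=\min(a,\sqrt a)$, which is 1-Lipschitz on $[0,\infty)$. Define
$$w_j(x)=t_j^{-1/2}\chi(a_j(x)),\qquad F_j(x)=w_j(x)\sqrt{P_{x,t_{j+3}}},\qquad F(x)=\bigl(\bar x,(F_j(x))_{j\in\mathbb Z}\bigr).$$
By (4), $w_j^2\le\min(t_j|x|^4,\ t_j^{-1}\log|\Gamma|)$, which is summable. So $F$ is a $\Gamma$-invariant map into a Hilbert space.

*Upper bound.* Lemma 5(b) and (4) give $|\nabla I_x(t_j)|^2\le4t_ja_{j-1}$. Hence $|\nabla a_j|^2\le t_j(16a_j+8a_{j-1})$. By Lemma 5(a), the squared local Lipschitz constant of $F_j$ at $x$ is at most
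$$2t_j^{-1}|\nabla a_j|^2+2w_j^2\cdot\frac{t_{j+3}}4\le36a_j+16a_{j-1}.$$
Integrate along the segment from $x$ to $y$, apply Cauchy–Schwarz, and sum over $j$. This gives
$$\|F(x)-F(y)\|^2\le(1+52\log|\Gamma|)\,|x-y|^2 .$$

*Lower bound.* Apply Lemma 6. In its first alternative, the coordinate $\bar x$ suffices. In the second, choose $j$ with $t_{j+1}\le t<t_{j+2}$. By (4),
$$a_j(x)\ge\tfrac12t_j\varepsilon\rho^2\ge\varepsilon/8 .$$
For $a\ge\varepsilon/8$ we have $\chi(a)\ge\sqrt{\varepsilon a/8}$, so $w_j(x)\ge\varepsilon\rho/4$. Since $t_{j+3}>2t$, (1) gives
$$\|F_j(x)-F_j(y)\|\ge w_j(x)\,T(2t)\ge\varepsilon\delta/80 .$$
This proves $c_2(\mathbb R^d/\Gamma)\lesssim\sqrt{\log(2|\Gamma|)}$.

The passage to a general metric space $X$ is as in [8]. We may assume that $X$ is finite. Given an embedding $f:X\to\mathbb R^d$, the map $x\mapsto|\Gamma|^{-1/2}(f(gx))_{g\in\Gamma}$ satisfies the same bi-Lipschitz bounds. It is equivariant for an action of $\Gamma$ that permutes blocks of coordinates. It therefore embeds $X/\Gamma$ into $\mathbb R^{d|\Gamma|}/\Gamma$ with those bounds, and we compose it with $F$. $\square$

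Taking $\Gamma=S_n$ gives the upper bounds in Corollary 4.

## 3. A stable sampler and $L_1$ quotients

In Sections 3 and 4, $|u-v|$ denotes Hamming distance. We use shared randomness to sample a uniform point from each multiset, in such a way that nearby multisets give nearby points. The link between such correlated rounding and EMD goes back to Charikar [16]. Analysing a random prefix tree through average distances is an idea of [5].

Order the $d$ coordinates uniformly at random. For a multiset $X$ and $v\in X$, let $r_k(X,v)$ be the mean distance from $v$ to the points of $X$ that agree with $v$ on the first $k$ coordinates. Put $r_k=0$ for $k\ge d$.

**Lemma 7.** $\sum_{k\ge0}\mathbb E\,r_k(X,v)\le d\log|X|$.

*Proof.* Let $N_k\ge1$ count the points agreeing with $v$ on the first $k$ coordinates. Conditionally on those coordinates, for $k<d$,
$$\mathbb E\log\frac{N_k}{N_{k+1}}\ge\mathbb E\Bigl(1-\frac{N_{k+1}}{N_k}\Bigr)=\frac{r_k}{d-k}\ge\frac{r_k}d .$$
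Sum over $k$. $\square$

**The sampler.** Put $J=\lceil\log_2d\rceil+1$ and $k_0=0$. A *seed* $\omega$ consists of the following choices, made independently for $j=1,\dots,J$:

- a length $k_j=\min(\kappa_j,d)$, where $\kappa_j$ is uniform in $\{2^{j-1},\dots,2^j-1\}$;
- a uniformly random order on the set $\{0,1\}^{k_j}\times[N]$ of *tickets*.

Note that $k_J=d$. An $N$-point multiset $X$ *owns* the ticket $(c,i)$ if at least $i$ of its points begin with the string $c$.

Start with the empty prefix. At step $j$, take the first owned ticket whose string extends the current prefix, and make that string the new prefix. Let $S_\omega(X)$ be the final string.

The number of owned tickets extending a prefix equals the number of points with that prefix. So, given the lengths, each owned ticket of step $j$ is taken with probability $1/N$. Given also the ticket orders up to step $j$, the output is uniform among the points with the current prefix. In particular, $S_\omega(X)$ is uniform in $X$.

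Write $X^\pi$ for $X$ with its coordinates listed in the order $\pi$.

**Proposition 8.** If $\pi$ is uniform and independent of $\omega$, then
$$\mathbb E\,|S_\omega(X^\pi)-S_\omega(Y^\pi)|\lesssim\log(2N)\operatorname{EMD}(X,Y).$$

*Proof.* By the triangle inequality, we may assume that $X=X_0+\{v\}$ and $Y=X_0+\{v'\}$, where $v,v'$ differ in one coordinate $i$. We must prove the bound $O(\log(2N)/N)$.

Let $\phi(u)$ be the distance from $u$ to $v$ ignoring coordinate $i$. Thus $\phi(v)=\phi(v')=0$, and the two outputs $s,s'$ satisfy
$$|s-s'|\le1+\phi(s)+\phi(s').$$

First fix $\pi$ and the lengths, and let $\ell$ be the position of $i$ in $\pi$. Let $\alpha_k$ be the mean of $\phi$ over the points of $X$ that share their first $k$ coordinates with $v$. Define $\alpha'_k$ in the same way from $Y$ and $v'$.

At each step, $X$ and $Y$ each own the tickets of $X_0$, which we call ordinary, and one extra ticket. Let $D_j$ be the event that the two prefixes first differ after step $j$. If $k_j<\ell$, the owned tickets coincide, so $D_j$ is empty. On $D_j$ at least one run takes its extra ticket, so $\Pr(D_j)\le2/N$.

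There are two contributions to $\mathbb E[\mathbf 1_{D_j}\phi(s)]$.

1. *The run for $X$ takes its extra ticket.* This has probability $1/N$ and contributes at most $\alpha_{k_j}/N$.

2. *The run for $X$ takes an ordinary ticket, and the run for $Y$ takes its extra ticket.* Before this step, both runs are at the length-$k_{j-1}$ prefix $a$ of $v'$. The run for $X$ takes the first ordinary ticket extending $a$. The run for $Y$ takes its extra ticket with probability $1/N$, and conditionally on that event the first ordinary ticket is uniform among those extending $a$. Adding $v$ to a multiset cannot increase the mean of $\phi$. So this case contributes at most $1/N$ times the mean of $\phi$ over the points of $X_0$ with prefix $a$. This is at most $2\alpha'_{k_{j-1}}/N$. If there are no such points, the case cannot occur.

The same argument applies to $s'$. With $\beta_k=\alpha_k+\alpha'_k$, we obtain
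$$\mathbb E\bigl[\,|s-s'|\ \big|\ \pi,(k_j)\bigr]\le\frac2N\sum_{j=1}^J\mathbf 1_{\{\ell<2^j\}}\bigl(1+\beta_{k_j}+\beta_{k_{j-1}}\bigr).\tag{5}$$

Now let $\pi$ and the lengths be random. The order $\pi'$ induced on the other $d-1$ coordinates is independent of $\ell$. Delete coordinate $i$ from $X$ to obtain $X^-$, and from $\{u\in X:u_i=v_i\}$ to obtain $X^=$. Then
$$\alpha_k=r_k(X^-,v)\ \text{ if }k<\ell,\qquad\alpha_k=r_{k-1}(X^=,v)\ \text{ if }k\ge\ell .$$
Bound $\alpha_k$ by the sum of these two quantities, with $r_{-1}=0$, and do the same for $\alpha'_k$. This gives $\beta_k\le\bar\beta_k$, where $\bar\beta_k$ depends only on $\pi'$ and vanishes for $k\ge d$. By the choice of $\kappa_j$ and Lemma 7,
$$\sum_{j=0}^J2^j\,\mathbb E\bar\beta_{k_j}\le2\sum_{k\ge0}\mathbb E\bar\beta_k\le8d\log N .$$
Finally, $\Pr(\ell<2^j)\le2^j/d$ and $\sum_{j=1}^J2^j\le8d$. So the expectation of (5) is at most $(16+48\log N)/N$. $\square$

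**Proof of Theorem 3 and of the $L_1$ part of Theorem 2.** Map $X$ to the function $(\pi,\omega)\mapsto S_\omega(X^\pi)$, viewed as an element of $L_1(\ell_1^d)$. For each $\pi$, the outputs for $X$ and $Y$ form a coupling of the uniform laws on $X^\pi$ and $Y^\pi$. By Birkhoff's theorem, their expected distance is at least $\operatorname{EMD}(X,Y)$. Proposition 8 gives the upper Lipschitz bound.

For Theorem 2, assume that the metric space $X$ is finite. Take an embedding $f$ of $X$ into a Hamming cube with distortion at most $2c_1(X)$, and send the orbit of $x$ to the multiset $\{f(gx):g\in\Gamma\}$. Every matching between two orbits joins points at least as far apart as the orbits. For closest representatives $x,y$, the matching $gx\leftrightarrow gy$ attains that distance on every pair. So this map into EMD has distortion at most $2c_1(X)$, and Theorem 3 applies with $N=|\Gamma|$.

Khot and Naor [2, §3] prove that $c_1(\{0,1\}^d/\Gamma)\gtrsim\log d$ for every transitive $\Gamma\le S_d$ with $|\Gamma|<2^{d/2}$. Applied to the regular action, this shows that the $L_1$ bound in Theorem 2 has the optimal order for *every* finite group. Hence Theorem 3 is optimal too. $\square$

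Since $\mathcal G_n=\{0,1\}^{\binom n2}/S_n$, we obtain $c_1(\mathcal G_n)\lesssim n\log n$.

## 4. The Euclidean embedding of all graphs

Theorem 2 alone gives only $c_2(\mathcal G_n)\lesssim n^{3/2}\sqrt{\log n}$. The further gain comes from the fact that, to resolve edit distance $\Delta$, it suffices to label about $n^2\log n/\Delta$ random vertices. The other vertices are described by their adjacencies to these. This device comes from isomorphism testing [17, 18]. We use the sampler to make it stable under edits.

### 4.1 A random function attached to a graph

Let $G$ have adjacency matrix $A$ with rows $A_v$, and let $X_G$ be the multiset of rows. Use the sampler with $N=d=n$.

For an order $\pi$ of the columns, let $s(\omega)$ be a vertex whose reordered row is $S_\omega(X_G^\pi)$. Break ties using a uniform order of the vertices, which we add to the seed. For each fixed $\pi$, the vertex $s(\omega)$ is then uniform. On pairs of independent seeds define
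$$\Phi_{G,\pi}(\omega,\omega')=A\bigl(s(\omega),s(\omega')\bigr),\qquad\|\Phi-\Psi\|=n^2\Pr_{\omega,\omega'}[\Phi\ne\Psi].$$
Vertices with equal rows have equal columns, so $\Phi_{G,\pi}$ does not depend on the tie-breaking. Consequently, for uniform $\pi$, the law of $\Phi_{G,\pi}$ depends only on the isomorphism class of $G$. The same is true of the numbers
$$R_k(G)=\sum_v\mathbb E\,r_k(X_G,A_v).$$

**Lemma 9.** Let $G'$ differ from $G$ in one edge, and let $H$ be any $n$-vertex graph.

(a) $\mathbb E_\pi\|\Phi_{G,\pi}-\Phi_{G',\pi}\|\lesssim\log n$.

(b) $\|\Phi_{G,\pi}-\Phi_{H,\pi'}\|\ge\frac23\operatorname{ed}(G,H)$ for all $\pi,\pi'$.

(c) For each power of two $k<2n$, there is a set $\mathcal N_k(G)$ of at most $n^{2k}$ of the functions $\Phi_{G,\pi}$ such that $\mathbb E_\pi\operatorname{dist}(\Phi_{G,\pi},\mathcal N_k(G))\le4R_k(G)$.

(d) $R_k(G)$ is nonincreasing in $k$ and vanishes for $k\ge n$. Moreover, $\sum_kR_k(G)\le n^2\log n$ and $|R_k(G)-R_k(G')|\le4n$.

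*Proof.* Write $\|\cdot\|_1$ for the entrywise norm. Let $(s,s')$ be any coupling of two uniform vertices, and let $(t,t')$ be an independent copy. For symmetric zero-one matrices $A,A'$, compare in turn $A(s,t)$, $A'(s',t)$, $A(s',t)$ and $A'(s',t')$. This gives
$$n^2\Pr[A(s,t)\ne A'(s',t')]\le2n\,\mathbb E|A_s-A'_{s'}|+\|A-A'\|_1.\tag{6}$$

(a) We have $\operatorname{EMD}(X_G,X_{G'})\le2/n$. Apply (6) and Proposition 8.

(b) This is Pikhurko's comparison of fractional and integral edit distance [19], and we include a proof. Let $B$ be the adjacency matrix of $H$, and put $B^{\sigma,\tau}(u,v)=B(\sigma u,\tau v)$. By Birkhoff's theorem, the two vertices sampled from one seed have the law of $(u,\sigma u)$, where $u$ is uniform and $\sigma$ is an independent random permutation. Let $\tau,\rho$ be independent copies of $\sigma$. Then
$$\|\Phi_{G,\pi}-\Phi_{H,\pi'}\|=\mathbb E\|A-B^{\sigma,\tau}\|_1 .$$
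Permuting rows shows that $\|B^{\sigma,\tau}-B^{\sigma,\sigma}\|_1=\|B^{\rho,\tau}-B^{\rho,\sigma}\|_1$. Therefore
$$2\operatorname{ed}(G,H)\le\|A-B^{\sigma,\sigma}\|_1\le\|A-B^{\sigma,\tau}\|_1+\|A-B^{\rho,\tau}\|_1+\|A-B^{\rho,\sigma}\|_1 .$$
Take expectations.

(c) Let $\pi^*$ agree with $\pi$ in its first $\min(2k,n)$ entries and list the remaining vertices in increasing order. Let $\mathcal N_k(G)$ consist of the functions $\Phi_{G,\pi^*}$.

Write $k=2^{j-1}$, so that $\min(k,n)\le k_j<2k$. With the same seed, the runs for $\pi$ and $\pi^*$ agree through step $j$. So the rows of their outputs $s,s^*$ agree on the first $\min(k,n)$ columns of $\pi$. Averaging the triangle inequality over all rows with that prefix gives
$$|A_s-A_{s^*}|\le r_k(X_G,A_s)+r_k(X_G,A_{s^*}).$$
Given $\pi$, both outputs are uniform. Hence $\mathbb E|A_s-A_{s^*}|\le2R_k(G)/n$. Apply (6) with $A'=A$.

(d) The bound on the sum follows from Lemma 7. For fixed $\pi$, group the rows by their first $k$ entries. Then $\sum_vr_k(X_G,A_v)$ is twice the sum of the squared Euclidean distances from the rows to their group means. This sum of squares cannot increase when the groups are refined. Inserting one row increases it by an amount in $[0,n]$. Since $G$ and $G'$ share $n-2$ rows, the last claim follows. $\square$

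### 4.2 Separating two graphs at one scale

Choose $\pi$ uniformly, and independently choose $m$ independent pairs of seeds. Record these pairs and the $m$ values of $\Phi_{G,\pi}$ on them, but do not record $\pi$. Let $P_{G,m}$ be the law of the record. It is an isomorphism invariant. If $G,G'$ differ in one edge, Lemma 9(a) and a union bound give
$$\operatorname{TV}(P_{G,m},P_{G',m})\lesssim\frac{m\log n}{n^2}.\tag{7}$$

**Lemma 10.** Let $\delta=\operatorname{ed}(G,H)$, and let $k<2n$ be a power of two. Suppose that $R_k(G),R_k(H)\le\delta/1000$ and $\mu:=m\delta/n^2\ge96k\log n$. Then $\operatorname{TV}(P_{G,m},P_{H,m})\ge1/2$.

*Proof.* Let $E_G$ be the event that the recorded values differ in at most $\mu/10$ places from the values of some member of $\mathcal N_k(G)$. Define $E_H$ in the same way. Lemma 9(c) and Markov's inequality give $P_{G,m}(E_G)\ge0.96$ and $P_{H,m}(E_H)\ge0.96$.

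Fix one member of $\mathcal N_k(G)$ and one of $\mathcal N_k(H)$. By Lemma 9(b), the number of sampled places where they differ is binomial with mean at least $2\mu/3$. By Chernoff's bound, it is at most $\mu/3$ with probability at most $e^{-\mu/12}$. A union bound gives
$$P_{H,m}(E_G\cap E_H)\le n^{4k}e^{-\mu/12}\le1/16 .$$
So $P_{H,m}(E_G)\le0.04+1/16$, which proves the lemma. $\square$

### 4.3 Proof that $c_2(\mathcal G_n)\lesssim n\log^{3/2}n$

Let $k\in[1,2n)$ and $\Delta\in[\frac12,n^2]$ range over powers of two. Put $b_1(G)=n^2$, and $b_k(G)=1000R_{k/2}(G)$ for $k\ge2$. By monotonicity and the sum bound in Lemma 9(d),
$$\sum_kk\,b_k(G)\lesssim n^2\log n.\tag{8}$$
Let $w_{k,\Delta}(G)$ be the length of $[\Delta,2\Delta]\cap[0,b_k(G)]$, and put $m(k,\Delta)=\lceil96kn^2(\log n)/\Delta\rceil$. The embedding is
$$F(G)=\Bigl(w_{k,\Delta}(G)\sqrt{P_{G,m(k,\Delta)}}\Bigr)_{k,\Delta}.$$

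*Lower bound.* Let $\delta=\operatorname{ed}(G,H)\ge1$, and choose $\Delta$ with $2\Delta\le\delta<4\Delta$. Let $k$ be the least power of two with $R_k(G),R_k(H)\le\delta/1000$. By Lemma 9(d), $k<2n$. By minimality, one of the graphs, say $G$, has $b_k(G)\ge\delta$. Hence $w_{k,\Delta}(G)=\Delta$. Lemma 10 and (1) give
$$\|F(G)-F(H)\|_2\ge\Delta/2\ge\delta/8 .$$

*Upper bound.* It suffices to consider $G,G'$ differing in one edge. By (1),
$$\|F(G)-F(G')\|_2^2\le2\sum_{k,\Delta}|w_{k,\Delta}(G)-w_{k,\Delta}(G')|^2+4\sum_{k,\Delta}w_{k,\Delta}(G)^2\operatorname{TV}\bigl(P_{G,m(k,\Delta)},P_{G',m(k,\Delta)}\bigr).$$
For each $k$, we have $\sum_\Delta|w_{k,\Delta}(G)-w_{k,\Delta}(G')|\le|b_k(G)-b_k(G')|\le4000n$. So the first sum is $O(n^2\log n)$.

In the second sum, (7) bounds the total variation by $O(k\log^2n/\Delta)$. Also $w_{k,\Delta}\le\Delta$ and $\sum_\Delta w_{k,\Delta}\le b_k$. By (8), the second sum is
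$$\lesssim\log^2n\sum_kk\,b_k(G)\lesssim n^2\log^3n.\qquad\square$$

## 5. Lower bounds

### 5.1 Graphs of bounded degree

Khot and Naor [2] showed that the quotient of a cube by the dual of a good code embeds poorly. We realize such a quotient by graphs, using an expander code [20] and gadgets in the style of Cai, Fürer and Immerman [21]. The robustness of related gadgets under edits was studied in [22]. Here a counting argument suffices.

Put $\eta=1/200$ and fix a large constant $D$. The binary entropy of $2\eta$ is less than $1/10$ of a bit. So the Gilbert–Varshamov bound gives a subspace $L\le\mathbb F_2^D$ of dimension at most $D/10$ such that every nonzero word of $L^\perp$ has weight at least $2\eta D$.

By Friedman's theorem [23], for every large even $r$ there is a simple $D$-regular graph $B$ on $r$ vertices with second adjacency eigenvalue at most $2\sqrt D\le\eta D$. For every vertex set $U$ of size $ur$, the standard spectral estimates give
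$$2e(U)\le(u+\eta)D|U|,\qquad e(U,\overline U)\ge(1-\eta)Dr\,u(1-u).\tag{9}$$
Let $q=Dr/2$ be the number of edges of $B$. At each vertex of $B$, identify the coordinates of $L$ with the incident edges.

For $b\in\mathbb F_2^{E(B)}$, define a graph $G_b$ as follows. Each $i\in V(B)$ has a *gadget* consisting of:

- *ports* $(i,e,\xi)$, for $e\ni i$ and $\xi\in\mathbb F_2$;
- *middle vertices* $(i,a)$ for $a\in L$, where $(i,a)$ is adjacent to $(i,e,a_e)$ for every $e\ni i$;
- a *hub*, adjacent to all other vertices of the gadget.

For each edge $e=ij$ and each $\xi$, join $(i,e,\xi)$ to $(j,e,\xi+b_e)$. The maximum degree is $D_0=|L|+2D$, and it is attained exactly at the hubs. Given a large $n$, take the largest even $r$ with $r(D_0+1)\le n$, and add isolated vertices to reach $n$ vertices. Then $r\gtrsim n$.

Changing one bit of $b$ changes four edges. Let
$$W=\bigl\{(a^i_e+a^j_e)_{e=ij}\ :\ a^i\in L\text{ for all }i\bigr\}.$$
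Translating the labels in gadget $i$ by $a^i$ shows that $G_b\cong G_{b+w}$ for every $w\in W$.

**Lemma 11.** Let $f$ be a $W$-invariant map from $\mathbb F_2^{E(B)}$ to a Hilbert space. For independent uniform $b,b'$ and a uniform edge $e$,
$$\mathbb E\|f(b)-f(b')\|^2\le\frac1{4\eta^2}\,\mathbb E\|f(b)-f(b+\mathbf 1_e)\|^2 .$$

*Proof.* The Fourier transform of $f$ is supported on $W^\perp$. A nonempty edge set $S\in W^\perp$ restricts to a word of $L^\perp$ at each vertex. It therefore has minimum degree at least $2\eta D$ on the set $U$ of its endpoints. By (9), $|U|\ge\eta r$, and so $|S|\ge\eta^2Dr=2\eta^2q$. The two expectations in the statement equal $2\sum_{S\ne\emptyset}\|\hat f(S)\|^2$ and $\frac4q\sum_S|S|\,\|\hat f(S)\|^2$, respectively. $\square$

**Lemma 12.** For every $b$, at most half of the vectors $b'$ satisfy $\operatorname{ed}(G_b,G_{b'})\le r/200$.

*Proof.* Let $\sigma$ be a vertex bijection from $G_b$ to $G_{b'}$ with at most $r/200$ mismatched pairs. Let $T\subseteq V(B)$ index the gadgets of $G_b$ that contain an endpoint of a mismatched pair. Then $|T|\le r/100$.

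Any union of components of $B-T$ has at most $D|T|$ outgoing edges in $B$. By (9), its size is at most $0.02r$ or at least $0.98r$. Adding components one at a time, we find a single component of size at least $0.96r$, and hence at least $0.98r$. Call it $U$.

For $i\in U$, the map $\sigma$ preserves the full neighbourhood of every vertex of gadget $i$. It therefore sends the hub to a hub, and sends the gadget onto a gadget $\phi(i)$. The map $\phi$ is injective. Ports are exactly the vertices with a neighbour outside their gadget. So ports go to ports, and middle vertices go to middle vertices. Write $\sigma(i,0)=(\phi(i),a^i)$.

If $e=ij$ is an edge inside $U$, then $e'=\phi(i)\phi(j)$ is an edge of $B$. Adjacency to $(i,0)$ forces $\sigma(i,e,\xi)=(\phi(i),e',\xi+a^i_{e'})$. Consequently
$$b'_{e'}=b_e+a^i_{e'}+a^j_{e'} .$$
Thus $U$, $\phi$ and $(a^i)_{i\in U}$ determine all but at most $0.02Dr$ bits of $b'$.

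Since $U$ is connected and $\phi$ preserves edges, there are at most $rD^r$ choices of $\phi$ for each $U$. For large $D$, the number of possible $b'$ is therefore at most
$$2^r\cdot rD^r\cdot2^{Dr/10}\cdot2^{0.02Dr}\le(4D)^r\,2^{0.12Dr}\le2^{q-1}.\qquad\square$$

**The bounded-degree part of Theorem 1.** Suppose that an embedding into $L_1$ is noncontracting and $\lambda$-Lipschitz on the graphs $G_b$. The square root of the $L_1$ metric embeds isometrically into Hilbert space. So Lemmas 11 and 12 give $r/400\le\lambda/\eta^2$, that is, $\lambda\gtrsim n$. This also covers $1\le p\le2$, since those spaces $L_p$ embed isometrically into $L_1$.

For $p>2$ we use Matoušek's extrapolation argument [24]. Given a real $W$-invariant function $f$, subtract a constant so that $g=\operatorname{sign}(f)|f|^{p/2}$ has mean zero. Put $\partial f=f(b)-f(b+\mathbf 1_e)$. Lemma 11 for $g$, the mean value theorem and Hölder's inequality give
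$$\|f\|_p^p\lesssim p^2\,\|\partial f\|_p^2\,\|f\|_p^{p-2}.$$
Hence $\|f(b)-f(b')\|_p\lesssim p\|\partial f\|_p$. Raise this to the power $p$ and integrate over the coordinates of an embedding into $L_p$. Lemma 12 then gives $\lambda\gtrsim n/p$.

For the upper bound, the class has diameter at most $D_0n$. So an equilateral embedding has distortion $O(n)$. $\square$

**The remaining parts of Corollary 4 and Theorem 2.** On adjacency matrices, the quotient Frobenius distance is $\sqrt{2\operatorname{ed}}$. Lemmas 11 and 12 therefore give the lower bound $\Omega(\sqrt n)$ for weighted graphs.

Next let $W$ act on $\mathbb R^q$ by sign changes. The orbits of the sign vectors $(-1)^b$ and $(-1)^{b'}$ are at distance
$$2\sqrt{\operatorname{dist}(b-b',W)}\ge\sqrt{\operatorname{ed}(G_b,G_{b'})},$$
where $\operatorname{dist}$ is Hamming distance. Changing one bit moves a sign vector by $2$. The same two lemmas give $c_2(\mathbb R^q/W)\gtrsim\sqrt q\ge\sqrt{\log|W|}$. So the Euclidean bound in Theorem 2 is optimal. $\square$

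### 5.2 The Euclidean distortion of all graphs is superlinear

Now put $q=\binom n2$. Let $f$ be a noncontracting, $\lambda$-Lipschitz embedding of $\mathcal G_n$ into Hilbert space. View $f$ as a function on $\{0,1\}^q$, and translate it to have mean zero. Put $h=\lceil10^4\lambda^2/q\rceil$. Then
$$\sum_S|S|\,\|\hat f(S)\|^2\le q\lambda^2/4\le h\,(q/200)^2 .$$
Split $f=f^{\le h}+f^{>h}$ by Fourier degree. By Markov's inequality, at least half of all labelled graphs satisfy both
$$\|f^{\le h}(G)\|\le\sqrt h\,q/100\qquad\text{and}\qquad\|f^{>h}(G)\|\le q/100 .$$

The coefficient $\hat f(S)$ depends only on the isomorphism type of the edge set $S$. There are at most $K=(2h)^{2h}$ types with at most $h$ edges. So $f^{\le h}$ takes values in a subspace of dimension at most $K$. In that subspace, the ball of radius $\sqrt h\,q/100$ is covered by at most $(3\sqrt h)^K$ balls of radius $q/100$.

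It follows that some set containing a fraction at least $\frac12(3\sqrt h)^{-K}$ of all labelled graphs has edit diameter at most $4q/100$. By Hoeffding's inequality, an edit ball of radius $q/4$ contains a fraction at most $n!\,e^{-q/8}$ of all labelled graphs. Hence $K\log(3\sqrt h)\gtrsim n^2$, which forces $h\gtrsim\log n/\log\log n$. By the definition of $h$,
$$\lambda\gtrsim n\sqrt{\log n/\log\log n}.$$
This completes the proof of Theorem 1. $\square$
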